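\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cp}{\mathfrak{c}}
\newcommand{\db}{\bar\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bulk}{\mathrm{bulk}}
\newcommand{\edge}{\mathrm{edge}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title[Random normal matrices and Painlev\'e transcendents]{Characteristic polynomials of random normal matrices: Painlev\'e asymptotics for arbitrary exponents}
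\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the large $N$ asymptotics, including the constant term, of joint moments of the characteristic polynomial of a random normal matrix. The potential is general, with a smooth simply connected droplet. The exponents are complex and restricted only by integrability. The points may lie in the bulk, at the boundary or outside the droplet, at any mutual distances. Every microscopic cluster of points contributes a factor that does not depend on the potential. One point at the boundary gives Painlev\'e IV and two points merging in the bulk give Painlev\'e V, as Dea\~no and Simm found for the Ginibre ensemble with integer exponents. This confirms their predictions on non-integer exponents and on universality for these two results, and proves their conjecture on the critical lemniscate ensemble.
\end{abstract}

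\maketitle

\section{Introduction and results}

This paper is concerned with the behaviour as $N\to\infty$ of
\begin{equation}\label{R}
R_N(\vec k,\vec z):=\E\Big(\prod_{i=1}^m|\det(M_N-z_i)|^{2k_i}\Big),\qquad \re k_i>-1 .
\end{equation}
Here $M_N$ is a random normal matrix whose eigenvalues have density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^2\prod_je^{-NV(\lambda_j)}$. For $V(\lambda)=|\lambda|^2$ these are the eigenvalues of the complex Ginibre ensemble. We call $z_i$ a \emph{charge} of strength $k_i$.

In the Ginibre case, Webb and Wong \cite{WW} treated one charge strictly inside the unit disc. Dea\~no and Simm \cite{DS} showed that Painlev\'e IV appears when a charge comes within $O(N^{-1/2})$ of the boundary, and Painlev\'e V when two charges collide in the bulk. Their proofs need integer strengths, except for a charge placed at the origin. They predicted that both formulae hold for other strengths and that the boundary formula is universal. The related orthogonal polynomials at the boundary were analysed in \cite{BGG}. For truncated unitary matrices, \cite{DMMS} allows non-integer strengths in the bulk and at the hard edge, and leaves the soft edge open. An extension of the Painlev\'e V formula to fractional strengths in the Ginibre case, due to Lee and Yang, is announced in \cite{BDHK}.

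Let us fix the class of potentials. Put $dA=d^2\lambda/\pi$ and $\rho=\partial\db V$. The equilibrium measure is $\rho1_S\,dA$, where $S$ is the \emph{droplet}. Let $\check V(z)=\ell+\int_S\log|z-\lambda|^2\rho\,dA$, with the constant $\ell$ chosen so that $\check V=V$ on $S$. We always assume that $V$ is admissible in the sense of \cite{HW}:
\begin{itemize}
\item $V\in C^2(\C)$ and $\liminf_{z\to\infty}V(z)/\log|z|^2>1$;
\item near $S$, the function $V$ is real-analytic and $\rho>0$;
\item $\partial S$ is a smooth Jordan curve, and $V>\check V$ off $S$.
\end{itemize}
Let $\phi$ map the exterior of $S$ conformally onto the exterior of the unit disc, with $\phi(z)\sim z/\cp$ at infinity and $\cp>0$. Let $\log\Lambda$ be the bounded harmonic function off $S$ with boundary values $\log\rho$. Let $\delta(z)$ be the signed distance to $\partial S$, positive inside. With $G$ the Barnes function, set
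\[
e_N(z)=e^{N(V(z)-\ell)}\sqrt{\frac{2\pi\rho(z)}{\Lambda(\infty)}},\qquad
T_N(k,z)=\frac{e_N(z)^k\,(N\cp^2\rho(z))^{k^2/2}}{G(1+k)} .
\]
For the Ginibre ensemble $\ell=\cp=\rho=\Lambda=1$. The strongest earlier result that we know for general $V$ is the following.

\begin{theorem}[Bourgade, Dubach, Hartung and Keles \cite{BDHK}]\label{th:bdhk}
Let the $k_i$ be nonnegative and bounded, and fix a small $\kappa>0$. If the $z_i\in S$ are at distance more than $N^{-1/2+\kappa}$ from each other and from $\partial S$, then
\begin{equation}\label{FH}
R_N(\vec k,\vec z)=\prod_iT_N(k_i,z_i)\prod_{i<j}\Big(\frac{\cp}{|z_i-z_j|}\Big)^{2k_ik_j}\big(1+O(N^{-\kappa/10})\big).
\end{equation}
\end{theorem}

The full range $\re k_i>-1$ and the Painlev\'e regimes for general $V$ are left open in \cite{BDHK}. Our results remove the restrictions on both strengths and positions.

\subsection{Boundary asymptotics}
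Let $\mathsf H_x[f]$ be the operator on $L^2(0,\infty)$ with kernel $f(x+u+v)$. All contours below are oriented upwards. Define
\[
a_k(y)=\int_{3+i\R}t^ke^{t^2/2-(t-2)y}\frac{dt}{2\pi i},\qquad
b_k(y)=\int_{1+e^{\pm5\pi i/6}\R_+}t^{-k}e^{-t^2/2+(t-2)y}\frac{dt}{2\pi i},
\]
and $F_k(x)=\det(1-\mathsf H_x[a_k]\mathsf H_x[b_k])$. Both $a_k$ and $b_k$ are $O(e^{-y})$ as $y\to+\infty$. The function $F_k(x)$ is entire in $(k,x)$ and tends to $1$ as $x\to+\infty$.

\begin{theorem}\label{th:one}
Fix $L>0$. Uniformly for $\delta(z)\ge-L/\sqrt N$ and for $k$ in compact subsets of $\re k>-1$,
\begin{equation}\label{one}
R_N(k,z)=T_N(k,z)\Big(F_k\big(2\sqrt{N\rho(z)}\,\delta(z)\big)+o(1)\Big).
\end{equation}
The function $\sigma=F_k'/F_k$ solves the $\sigma$-form of Painlev\'e IV,
\begin{equation}\label{P4}
(\sigma'')^2+4(\sigma')^2(\sigma'+k)-(x\sigma'-\sigma)^2=0 .
\end{equation}
For real $k>-1$ we have $F_k>0$ on $\R$ and, as $x\to-\infty$,
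\begin{equation}\label{tail}
F_k(x)\sim\frac{G(1+k)}{(2\pi)^{k/2}}\,|x|^{-k^2}e^{-kx^2/2},\qquad
\sigma(x)=-kx-\frac{k^2}{x}+o(1/x).
\end{equation}
\end{theorem}
\begin{proof}See Section \ref{se:edge}.\end{proof}

For $V=|\lambda|^2$ and $k\in\mathbb N$, formula \eqref{one} is \cite[Theorem 1.3]{DS}, and $F_k$ is the distribution function of the largest eigenvalue of a $k\times k$ GUE matrix. Determinants of parabolic cylinder type that solve \eqref{P4} for real $k$ were studied in \cite{XXZ}.

Let $\mathcal Z_n(t)$ be the partition function of $n$ eigenvalues in the lemniscate potential $|\lambda|^{2d}-t(\lambda^d+\bar\lambda^d)$. The following is Conjecture 1 of \cite{DS}.

\begin{corollary}\label{cor:lem}
If $t=d^{-1/2}(1-\tau/\sqrt N)$ with $\tau\in\R$ fixed, then
\[
\frac{\mathcal Z_{Nd}(t)}{\mathcal Z_{Nd}(0)}=e^{(Ntd)^2-Nt^2d(d-1)/2}\prod_{l=1}^{d}F_{l/d-1}(2\tau)\,(1+o(1)).
\]
\end{corollary}

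\subsection{Two charges merging in the bulk}
For $y,s>0$ define
\[
a_{k_1,k_2}(y)=\int_{\frac14+e^{\pm i\pi/4}\R_+}\frac{(\frac12+t)^{k_1}}{(\frac12-t)^{k_2}}\,e^{-yt}\frac{dt}{2\pi i},\qquad
F_{k_1,k_2}(s)=\det\big(1-\mathsf H_s[a_{k_1,k_2}]\mathsf H_s[a_{k_2,k_1}]\big).
\]
This determinant is entire in $(k_1,k_2)$, is real-analytic in $s$, and tends to $1$ as $s\to\infty$.

\begin{theorem}\label{th:two}
Suppose that $\sqrt N\delta(z_i)\to+\infty$ for $i=1,2$, and that $s=N\rho(z_1)|z_1-z_2|^2$ is bounded away from $0$. Uniformly on compact subsets of $\re k_1,\re k_2>-1$,
\[
R_N(\vec k,\vec z)=T_N(k_1,z_1)T_N(k_2,z_2)\Big(\frac{\cp}{|z_1-z_2|}\Big)^{2k_1k_2}\big(F_{k_1,k_2}(s)+o(1)\big).
\]
The function $\sigma=sF'_{k_1,k_2}/F_{k_1,k_2}$ solves the $\sigma$-form of Painlev\'e V,
\begin{equation}\label{P5}
(s\sigma'')^2=\big(\sigma-s\sigma'+2(\sigma')^2+(k_1+k_2)\sigma'\big)^2-4(\sigma')^2(\sigma'+k_1)(\sigma'+k_2).
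\end{equation}
\end{theorem}
\begin{proof}See Section \ref{se:bulk}.\end{proof}

This extends \cite[Theorems 1.5 and 1.7]{DS}. The case $s\to0$ is covered by the next theorem.

\subsection{Arbitrary configurations of charges}
Let $\vec z=\vec z(N)$ be any bounded sequence in $\C^m$. After passing to a subsequence it has the following structure. The \emph{outer} indices $i\in O$ satisfy $\sqrt N\delta(z_i)\to-\infty$. The other indices split into \emph{clusters} $I$, such that $\sqrt N|z_i-z_j|$ is bounded within a cluster and tends to infinity between clusters. A cluster has type $\#=\bulk$ if $\sqrt N\delta(z_i)\to+\infty$ on it, and type $\#=\edge$ if this quantity is bounded.

Choose a base point $z_I$ within $O(N^{-1/2})$ of the cluster. In the bulk put $\nu_I=1$. At the edge take $z_I\in\partial S$ and let $\nu_I$ be the inward unit normal. Along a further subsequence,
\[
\sqrt{N\rho(z_I)}\,(z_i-z_I)/\nu_I\to\xi_i,\qquad i\in I .
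\]
The integral \eqref{R} diverges when charges of total strength at most $-1$ coincide. We therefore assume that, for some $\varepsilon>0$ and all $i$,
\begin{equation}\label{int}
\sum_{j:\,|z_j-z_i|\le\varepsilon/\sqrt N}\min(\re k_j,0)\ge\varepsilon-1 .
\end{equation}
Put $K=\sum_ik_i$ and $K_I=\sum_{i\in I}k_i$, and define
\begin{align*}
E_N={}&\cp^{K^2}\prod_{i\notin O}e_N(z_i)^{k_i}\prod_I(N\rho(z_I))^{K_I^2/2}\,{\prod_{i<j}}^{*}|z_i-z_j|^{-2k_ik_j}\\
&\times\prod_{i\in O}\Big(e^{N(\check V(z_i)-\ell)}|\phi(z_i)|^{2K}\sqrt{\tfrac{\Lambda(z_i)}{\Lambda(\infty)}}\Big)^{k_i}
\prod_{i,j\in O}\Big|\frac{\phi(z_i)-\phi(z_j)}{(z_i-z_j)(\phi(z_i)\overline{\phi(z_j)}-1)}\Big|^{k_ik_j}.
\end{align*}
The starred product omits pairs in the same cluster and pairs of outer indices. The last product includes $i=j$, and a difference quotient at coinciding points means $\phi'$.

\begin{theorem}\label{th:main}
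There are functions $F^{\bulk}(\vec k,\vec\xi)$ and $F^{\edge}(\vec k,\vec\xi)$, independent of $V$, holomorphic in $\vec k$ and positive for real $\vec k$, such that
\begin{equation}\label{main}
R_N(\vec k,\vec z)=E_N\Big(\prod_IF^{\#}(\vec k_I,\vec\xi_I)+o(1)\Big).
\end{equation}
Here $\#$ is the type of $I$. The convergence is uniform on compact sets of $\vec k$ that satisfy \eqref{int}.
\end{theorem}
\begin{proof}See Section \ref{se:main}, where $F^\#$ is defined as a limit of Fredholm determinants.\end{proof}

\begin{remark}
For a single bulk charge $F^{\bulk}=1/G(1+k)$. Hence \eqref{FH} holds with error $o(1)$ for all $\re k_i>-1$, as soon as the distances in Theorem \ref{th:bdhk} are $\gg N^{-1/2}$. Theorems \ref{th:one} and \ref{th:two} show that this scale is optimal. Unlike \cite{BDHK}, we give no rate of convergence and include no additional smooth linear statistic. We also do not identify $F^\#$ in closed form for clusters larger than those of Theorems \ref{th:one} and \ref{th:two}.
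\end{remark}

The proof has two steps. First we show that, up to a quadratic polynomial in $\vec k$, the logarithm of $R_N$ depends only on microscopic neighbourhoods of the charges. Then we read off the polynomial from the cases of one or two unit charges. Separating a local singularity from its long range part, and comparing with a solvable model, is the strategy of \cite{BDHK}, where the main tool is Ward identities. We use instead a bound on third cumulants. It combines H\"ormander's estimate, as used in \cite{AHM}, with ideas from Wiener--Hopf factorisation \cite{BS} and commutator bounds for cumulants \cite{BrD}.

Section \ref{se:op} treats unit charges, and Section \ref{se:long} contains the cumulant bound. Theorem \ref{th:main} is proved in Section \ref{se:main}. The Painlev\'e functions are identified in Sections \ref{se:edge} and \ref{se:bulk}. Throughout, $N$ is large and $C,c>0$ denote constants independent of $N$.

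\section{Orthogonal polynomials and unit charges}\label{se:op}

Let $p_n$ be the orthonormal polynomials in $L^2(e^{-NV}dA)$, with leading coefficients $h_n^{-1/2}$. Put $B_n(z,w)=\sum_{j<n}p_j(z)\overline{p_j(w)}$ and $\cK_n(z,w)=B_n(z,w)e^{-N(V(z)+V(w))/2}$. The eigenvalues form a determinantal process with kernel $\cK_N$. By \cite{AV},
\begin{equation}\label{AV}
\begin{split}
R_N(1,z)&=h_NB_{N+1}(z,z),\\
R_N((1,1),(z,w))&=h_Nh_{N+1}\frac{B_{N+2}(z,z)B_{N+2}(w,w)-|B_{N+2}(z,w)|^2}{|z-w|^2}.
\end{split}
\end{equation}

For $\tau$ near $1$, let $S_\tau$, $\phi_\tau$ and $\check V_\tau/\tau$ be the objects $S$, $\phi$ and $\check V$ for the potential $V/\tau$. Let $\mathcal Q_\tau$ and $H_\tau$ be bounded and holomorphic off $S_\tau$, real at infinity, with real parts $V$ and $\frac14\log\rho$ on $\partial S_\tau$. These functions and $\phi_\tau$ continue across $\partial S_\tau$ and depend smoothly on $\tau$. Off $S_\tau$ we have $\check V_\tau=\re\mathcal Q_\tau+2\tau\log|\phi_\tau|$ and $\partial_\tau\check V_\tau=2\log|\phi_\tau|$. The curve $\partial S_\tau$ moves with normal speed $|\phi_\tau'|/(2\rho)$. For these facts see \cite{HW}.

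\begin{theorem}[Hedenmalm and Wennman \cite{HW}]
There is $\varepsilon_0>0$ such that, uniformly for $\tau=n/N\in[1-\varepsilon_0,1+\varepsilon_0]$ and for $z$ within $O(N^{-1/2})$ of $\C\setminus S_\tau$,
\begin{equation}\label{HW}
p_n(z)=(N/2\pi)^{1/4}\phi_\tau'(z)^{1/2}\phi_\tau(z)^ne^{N\mathcal Q_\tau(z)/2+H_\tau(z)}\big(1+O(1/N)\big).
\end{equation}
\end{theorem}

The standard bound $B_n(z,z)\le CNe^{N\check V_{n/N}(z)}$ \cite{AHM} makes degrees below $(1-\varepsilon_0)N$ exponentially negligible near $\partial S$ and off $S$. Formula \eqref{HW} gives, for $z\notin S$ and $-1\le j\le\varepsilon_0N$,
\begin{gather}
h_N\sim\cp\,e^{-N\ell}\sqrt{\frac{2\pi}{N\Lambda(\infty)}},\qquad h_{N+1}\sim\cp^2h_N,\qquad
|p_N|^2\sim\sqrt{\frac{N\Lambda}{2\pi}}\,|\phi'|e^{N\check V},\label{norms}\\
p_{N-j}=p_N\phi^{-j}e^{O((1+j^2)/N)},\qquad |p_{N-j}|\le C|p_N||\phi|^{-j}.\label{ratio}
\end{gather}
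The last bound uses $|\phi_\tau|\ge|\phi|$ for $\tau\le1$.

Let $\Phi$ be the standard normal distribution function, and set
\[
B^{\bulk}(\xi,\xi')=e^{\xi\bar\xi'},\qquad B^{\edge}(\xi,\xi')=e^{\xi\bar\xi'}\Phi(\xi+\bar\xi'),\qquad
\cK^\#=B^\#e^{-(|\xi|^2+|\xi'|^2)/2}.
\]
We have $B^\#=\int\beta(\xi,t)\overline{\beta(\xi',t)}\,dt$, taken over $\R$ or $\R_+$ respectively, where $\beta=(2\pi)^{-1/4}e^{t\xi-\xi^2/2-t^2/4}$ is the Bargmann kernel. So $\cK^\#$ is a projection kernel, and its Gram determinants, including the confluent ones, are strictly positive.

For a cluster $I$ put $z(\xi)=z_I+\nu_I\xi/\sqrt{N\rho(z_I)}$. Locally uniformly $NV(z(\xi))=|\xi|^2+2\re\pi_N(\xi)+o(1)$, where $\pi_N$ is a quadratic polynomial. The next lemma is essentially known \cite{AHM,HW}. We recall the argument because the base point varies with $N$.

\begin{lemma}\label{lem:local}
Let $n=N+o(\sqrt N)$. Locally uniformly,
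\[
(N\rho(z_I))^{-1}e^{-\pi_N(\xi)-\overline{\pi_N(\xi')}}B_n(z(\xi),z(\xi'))\to B^\#(\xi,\xi').
\]
Moreover $\cK_n(z,w)=o(N)$ if $z$ and $w$ are within $O(N^{-1/2})$ of two different clusters.
\end{lemma}
\begin{proof}
The functions are holomorphic in $(\xi,\bar\xi')$. By Cauchy--Schwarz and Montel's theorem it suffices to treat $\xi=\xi'$.

In the bulk, the mean value inequality on discs of radius $M/\sqrt N$, with $M$ large, gives the upper bound. For the lower bound, cut off the peak function $e^{\pi_N(\cdot)}B^{\bulk}(\cdot,\xi)$ at that radius. The disc lies in $S_{n/N}$. H\"ormander's estimate with weight $N\check V_{n/N}+\log(1+|z|^2)$ then corrects the cut-off function to a polynomial of degree less than $n$, with relative error tending to $0$ as $M\to\infty$.

At the edge put $x=2\re\xi$. For $j=O(\sqrt N)$, formula \eqref{HW} gives
\[
|p_{N-j}|^2e^{-NV}\sim\sqrt{N\rho/2\pi}\,|\phi'|\exp\Big(-\tfrac12\big(x-j|\phi'|/\sqrt{N\rho}\big)^2\Big)
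\]
at $z(\xi)$. For larger $j\le\varepsilon_0N$ it gives the bound $C\sqrt Ne^{-cj^2/N}$. The Riemann sum is asymptotic to $N\rho\,\Phi(x)$.

Finally, $\int|\cK_n(z,\cdot)|^2dA=\cK_n(z,z)$, and the same identity holds for $\cK^\#$. Hence no mass of $|\cK_n(z,\cdot)|^2$ escapes from the microscopic scale. The mean value inequality at $w$ gives the last claim.
\end{proof}

We call $\mathbf e_i$ and $\mathbf e_i+\mathbf e_j$ $(i\le j)$ the \emph{test vectors}, where $\mathbf e_i$ are the unit vectors of $\R^m$. At these values of $\vec k$ define
\begin{equation}\label{test}
F^\#(\mathbf e_i,\vec\xi)=\cK^\#(\xi_i,\xi_i),\qquad
F^\#(\mathbf e_i+\mathbf e_j,\vec\xi)=\frac{\cK^\#(\xi_i,\xi_i)\cK^\#(\xi_j,\xi_j)-|\cK^\#(\xi_i,\xi_j)|^2}{|\xi_i-\xi_j|^2},
\end{equation}
taking the limit if $\xi_i=\xi_j$. Also put $F^\#(0,\vec\xi)=1$. All these numbers are positive.

\begin{lemma}\label{lem:test}
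Formula \eqref{main} holds when $\vec k$ is a test vector.
\end{lemma}
\begin{proof}
If no outer index is involved, insert \eqref{norms} and Lemma \ref{lem:local} into \eqref{AV}. Confluent points are covered because the convergence is holomorphic.

Let $z$ be an outer point. Consider the vectors $v(z)=(p_{N+1-j}(z)/p_{N+1}(z))_{j\ge0}$, completed by zeros, and $v_0(z)=(\phi(z)^{-j})_{j\ge0}$. Choose $J=o(\sqrt N)$ with $J|\delta(z)|\to\infty$. Use the first part of \eqref{ratio} for $j\le J$ and the second for $j>J$. This shows that $\|v-v_0\|=o(\|v_0\|)$ in $\ell^2$, and that the indices $j>J$ carry a vanishing proportion of the norm. We have
\[
\|v_0(z)\|^2=\frac{|\phi(z)|^2}{|\phi(z)|^2-1},\qquad
\frac{\|v_0(z)\wedge v_0(w)\|}{\|v_0(z)\|\|v_0(w)\|}=\Big|\frac{\phi(z)-\phi(w)}{\phi(z)\overline{\phi(w)}-1}\Big| .
\]
The first identity and \eqref{norms} settle the case of one outer charge.

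For two outer charges the second identity gives the claim, provided that $v$ can be replaced by $v_0$ in the wedge product. If $|z-w|\ge|\delta(z)|/4$ this is clear, since the ratio is bounded below. Otherwise the ratio is comparable to $|z-w|/|\delta(z)|$. Cauchy's estimate then shows that the increment of $v-v_0$ from $z$ to $w$ is $o(\|v_0(z)\||z-w|/|\delta(z)|)$, which suffices.

If $w$ belongs to a cluster, Lemma \ref{lem:local} gives $\sum_{j\le J}|p_{N+1-j}(w)|^2=o(B_{N+2}(w,w))$. By Cauchy--Schwarz the off-diagonal term in \eqref{AV} is negligible, and the claim follows from the one-point asymptotics.
\end{proof}

\section{The long range part of the interaction}\label{se:long}

In this section we use the variable $w=\sqrt N\lambda$, and put $w_i=\sqrt Nz_i$. For complex $f$ let $X(f)=\sum_jf(\sqrt N\lambda_j)$ and
\begin{equation}\label{D}
\cD(f)=\E\big(e^{X(f)}\big)\exp\big(-\E X(f)-\tfrac12\operatorname{Var}X(f)\big).
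\end{equation}
The variance is taken bilinear, without conjugation. Adding a constant to $f$ does not change $\cD(f)$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\chi_{z,r}(w)=\chi(|w-z|/r)$ and
\[
a_r=-2\sum_ik_i\chi_{w_i,r},\qquad f_L=\int_0^La_r\frac{dr}r,\qquad f_\infty=\sum_ik_i\log|w-w_i|^2 .
\]
The $i$-th term of $f_L$ vanishes for $|w-w_i|\ge L$. For $|w-w_i|\le L/2$ it equals $k_i\log|w-w_i|^2$ plus a constant. By dominated convergence, $\cD(f_L)\to\cD(f_\infty)$ as $L\to\infty$ with $N$ fixed. The point of this section is that the convergence is uniform.

\begin{proposition}\label{prop:loc}
Let $\vec k$ be bounded and assume \eqref{int}. There are $C$ and $r_0$, independent of $N$, $\vec k$ and $\vec z\in\C^m$, such that for $L\ge r_0$
\[
|\cD(f_L)|\le C,\qquad|\cD(f_\infty)-\cD(f_L)|\le CL^{-1/3}.
\]
If $\vec k$ is real, then also $\cD(f_L)\ge1/C$.
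\end{proposition}

Write $\Sigma=\sqrt NS$ and $d(w)=\dist(w,\Sigma)$. Let $\mathcal A$ be the algebra of bounded Lipschitz functions on $\C$ that are holomorphic off $\Sigma$. The symbol $\|\cdot\|$ denotes the norm of $L^2(dA)$ or the operator norm.

\subsection{Splitting a bump function}

\begin{lemma}\label{lem:split}
For $z\in\C$ and $r\ge1$ we can write $\chi_{z,r}=\alpha+\bar\alpha$ with $\alpha=\alpha_{z,r}=u+\eta$, where $u\in\mathcal A$, $\eta$ is real, and
\[
|u|\le C,\quad|\db u|\le C/r,\quad\|\db u\|\le C,\quad|\eta|\le C\min(1,d/r),\quad\|(1+d)^{-5}\eta\|\le Cr^{-1/2}.
\]
Both $u$ and $\eta$ depend continuously on $r$.
\end{lemma}
\begin{proof}
Extend $\phi$ to a bi-Lipschitz map of the plane. Let $f$ be the function on the unit circle with $f(\phi(w/\sqrt N))=\chi_{z,r}(w)$ on $\partial\Sigma$. Put $U(\zeta)=\frac12\hat f(0)+\sum_{n>0}\hat f(-n)\zeta^{-n}$ for $|\zeta|\ge1$, and $U(\zeta)=U(1/\bar\zeta)$ for $|\zeta|<1$. Then $2\re U=f$ on the circle.

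Suppose that $f\ne0$. Let $\zeta_0$ be a point of its support and put $t=r/\sqrt N$. We claim that
\[
|U|\le C,\qquad|\nabla U(\zeta)|\le Ct\,(t+|\zeta-\zeta_0|)^{-2}.
\]
If $t\le1$, then $f$ is supported within $Ct$ of $\zeta_0$ and $|\hat f(n)|\le Ct(1+t|n|)^{-3}$. This gives $|U|\le C$ and $|\nabla U|\le C/t$. At distance more than $2Ct$ from $\zeta_0$, the claim follows from the Cauchy integral for $U$. If $t>1$, use $|\hat f(n)|\le Ct^{-1}|n|^{-3}$ for $n\ne0$.

Let $\tilde u(w)=U(\phi(w/\sqrt N))$. Define $u=\tilde u$ off $\Sigma$ and $u=\frac12\chi_{z,r}+i\im\tilde u$ on $\Sigma$, and put $\eta=\frac12\chi_{z,r}-\re u$. Then $u\in\mathcal A$, $\eta=0$ on $\Sigma$, both are bounded, and
\[
|\nabla u|+|\nabla\eta|\le Cr(r+|w-z|)^{-2}.
\]
This gives all the bounds except the last. Integrating from the nearest point of $\Sigma$ gives $|\eta|\le Cd(1+d)^2r(r+|w-z|)^{-2}$. For $s,D\ge1$ the set $\{0<d\le D,\ |w-z|\le s\}$ has area at most $CDs$. Summing over dyadic $D\ge1$ and $s\ge r$ gives $\|(1+d)^{-5}\eta\|^2\le C/r$. Continuity holds because the construction is linear in $\chi_{z,r}$.
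\end{proof}

\subsection{Tilted projections}
Put $W(w)=NV(w/\sqrt N)$, $\check W(w)=N\check V(w/\sqrt N)$ and $\theta=e^{(\check W-W)/2}$. Admissibility gives $V-\check V\ge c\log(1+\dist(\cdot,S)^2)$. Hence $\theta\le C_p(1+d)^{-p}$ for each $p$ and large $N$.

Let $\cH=\{qe^{-W/2}:\deg q<N\}\subset L^2$ and let $\Pi$ be the orthogonal projection onto $\cH$. Then $\E e^{X(g)}=\det(\Pi e^g\Pi)$, the determinant being taken on $\cH$. Let $\cL=e^{-W/2}\db\,e^{W/2}$. Let $\cV$ consist of the $v\in W^{1,2}_{\rm loc}$ with $\cL v=0$ off $\Sigma$ and $e^{W/2}v=O(|w|^{N-1})$ at infinity. This space is a module over $\mathcal A$, and the kernel of $\cL$ in $\cV$ is $\cH$. We need two standard facts.

First, there is a linear map $\mathcal J:L^2(\Sigma)\to\cV$ with
\begin{equation}\label{Hor}
\cL\mathcal Jg=g,\qquad\|(1+d)^p\mathcal Jg\|\le C_p\|g\| .
\end{equation}
Indeed, $\psi=\check W+\log(1+|w|^2/N)$ is subharmonic, and $\partial\db\psi\ge c$ on $\Sigma$. H\"ormander's estimate gives a minimal solution with $\int|\mathcal Jg|^2\theta^{-2}(1+|w|^2/N)^{-1}dA\le C\|g\|^2$. This implies both \eqref{Hor} and the growth condition.

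Second, for $v\in\cV$,
\begin{equation}\label{pt}
|v|\le C\theta\,\big(\|v\|_{L^2(d\le1)}+\|\cL v\|_\infty\big).
\end{equation}
On a unit disc centred in $\Sigma$, the function $W$ differs from an affine function by $O(1)$. So on $\Sigma$ the bound follows from the Cauchy--Pompeiu formula. Off $\Sigma$ apply the maximum principle to $\log|v/\theta|$.

Fix $C_0$. We call a bounded function $A=u_A+\eta_A$ \emph{$\epsilon$-slow} if
\[
u_A\in\mathcal A,\qquad|\db u_A|\le\epsilon,\qquad|\eta_A|\le C_0\log(1+d),\qquad\|(1+d)^{-5}\eta_A\|\le\epsilon .
\]
No uniform bound on $|u_A|$ is required. For $v=e^{\eta_A}v'$ in $e^A\cV=e^{\eta_A}\cV$, put $\cL_Av=(\cL-\db u_A)v'$. The kernel of $\cL_A$ is $e^A\cH$. For $u\in\mathcal A$ we have $\cL_A(uv)=u\cL_Av+v\db u$.

\begin{lemma}\label{lem:proj}
Let $A$ and $A'$ be $\epsilon$-slow, with $\epsilon$ small in terms of $V$ and $C_0$, and put $g=A+\bar A'$. Then $\Pi e^g\Pi$ is invertible on $\cH$, and
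\[
P=e^A(\Pi e^g\Pi)^{-1}\Pi e^{\bar A'}
\]
is a projection onto $e^A\cH$ with $\|P\|\le2$. With $Q=1-P$, every $v\in e^A\cV$ satisfies
\begin{equation}\label{basic}
\|Qv\|\le C\|\cL_Av\|,\qquad|v|\le C(1+d)^{-6}\big(\|v\|+\|\cL_Av\|_\infty\big).
\end{equation}
\end{lemma}
\begin{proof}
If $\cL_Av$ is bounded, then so is $v'$, by \eqref{pt} applied to $e^{-u_A}v'$. Now apply \eqref{pt} to $v'$ and absorb the term $\epsilon\|v'\|_\infty$. This gives $|v'|\le C\theta(\|v\|+\|\cL_Av\|_\infty)$, and hence the second bound in \eqref{basic}.

Let $v\in e^A\cH$ have norm $1$. Then $|v'|\le C\theta$, so $\|v-v'\|\le C\epsilon$. Also $v'-\mathcal J(v'\db u_A)\in\cH$, so $\dist(v,\cH)\le C\epsilon$. The spaces $e^A\cH$ and $\cH$ have the same dimension. Hence the orthogonal projection $\Pi_A$ onto $e^A\cH$ satisfies $\|\Pi_A-\Pi\|\le C\epsilon$, and likewise for $A'$. So $\Pi_{A'}:e^A\cH\to e^{A'}\cH$ has an inverse of norm at most $2$. This proves invertibility, and $P$ is $\Pi_{A'}$ followed by that inverse.

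Finally, $\mathcal J_A=e^{\eta_A}\mathcal J(1-(\db u_A)\mathcal J)^{-1}$ is a right inverse of $\cL_A$, and it is bounded by \eqref{Hor}. Thus $Qv=Q\mathcal J_A\cL_Av$.
\end{proof}

The adjoint $P^*$ is the projection that belongs to the pair $(A',A)$, so it obeys the same estimates. By \eqref{basic}, $|Pv|\le C(1+d)^{-6}\|v\|$. Consequently, for any function $f$,
\begin{equation}\label{Pbd}
|P(x,y)|\le C(1+d(x))^{-6},\qquad\|fP\|_{\HS}+\|Pf\|_{\HS}\le C\|(1+d)^{-6}f\| .
\end{equation}

\subsection{Commutators and the third cumulant}

\begin{lemma}\label{lem:comm}
Let $P$ be as in Lemma \ref{lem:proj} and let $r,r'\ge1$. Put $T=Q\alpha_{z,r}P$ and $\chi'=\chi_{z',r'}$. Then
\[
|T(x,y)|\le Cr^{-1/2},\qquad\|P\chi'Q\|_{\HS}\le C,\qquad\|[\chi',T]\|_{\HS}\le Cr^{-1/2}.
\]
\end{lemma}
\begin{proof}
Write $\alpha_{z,r}=u+\eta$, $\alpha_{z',r'}=u'+\eta'$, $T_u=QuP$ and $T_\eta=Q\eta P$. Since $\cL_AT_uv=\db u\cdot Pv$, the bounds \eqref{basic} and \eqref{Pbd} give
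\begin{equation}\label{Tu}
|T_uv|\le Cr^{-1}(1+d)^{-6}\|v\|,\qquad\|T_u\|\le Cr^{-1},\qquad\|T_u\|_{\HS}\le C .
\end{equation}
By \eqref{Pbd}, $\|T_\eta\|_{\HS}\le Cr^{-1/2}$ and $|T_\eta v|\le|\eta Pv|+|P\eta Pv|\le Cr^{-1/2}\|v\|$. The first claim follows, because $T=TP$ and $\|P(\cdot,y)\|\le C$.

The last bound in \eqref{Tu} gives $\|(1-\Pi_A)u'\Pi_A\|_{\HS}\le C$. The square of this norm is $\|u'\Pi_A\|_{\HS}^2-\|\Pi_Au'\Pi_A\|_{\HS}^2$, which does not change when $u'$ is replaced by $\bar u'$. Now $QfP=Q(1-\Pi_A)f\Pi_AP$ for every $f$, and the same argument applies to $P^*$. Therefore
\begin{equation}\label{Hank}
\|QfP\|_{\HS}+\|PfQ\|_{\HS}\le C\qquad\text{for }f=u',\ \bar u',\ \eta',
\end{equation}
where the case $f=\eta'$ follows from \eqref{Pbd}. This proves the second claim.

For the third, note that $\|[\chi',T_\eta]\|_{\HS}\le2\|T_\eta\|_{\HS}$. Also $\|\eta'T_u\|_{\HS}+\|T_u\eta'\|_{\HS}\le C/r$, by \eqref{Tu} and \eqref{Pbd}. The kernels of $[\bar u',T_u]$ and $[u',T_u]$ have the same modulus. So it remains to bound
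\[
[u',T_u]=(Pu'Q)T_u-T_u(Pu'Q)+Q[u',T_u]P .
\]
The first two terms have Hilbert--Schmidt norm $O(1/r)$, by \eqref{Tu} and \eqref{Hank}. For $v\in e^A\cH$, the function $[u',T_u]v$ lies in $e^A\cV$, and
\[
\cL_A[u',T_u]v=\db u'\cdot T_uv+\db u\cdot Qu'v .
\]
By \eqref{basic}, the last term has Hilbert--Schmidt norm at most $C(\|\db u'\|/r+\|\db u\|_\infty\|Qu'P\|_{\HS})\le C/r$.
\end{proof}

Let $\kappa^g_n$ be the $n$-th derivative of $g\mapsto\log\E e^{X(g)}$, a symmetric multilinear form. Varying $A$ and $A'$ in the formula for $P$ gives
\begin{equation}\label{var}
\dot P=Q\dot AP+P\dot{\bar A}'Q .
\end{equation}
We have $\kappa_1^g(a)=\tr(aP)$. Varying $\bar A'$ gives $\kappa_2^g(a,b)=\tr(aPbQ)$. Varying $A$ in the direction $\alpha$, with $T=Q\alpha P$, then gives
\[
\kappa_3^g(a,b,\alpha)=\tr(aTbQ)-\tr(aPbT)=\tr\big(PbQ\,[a,T]\big).
\]
For real $a$ and $b$, the number $\kappa_3^g(a,b,\bar\alpha)$ is the conjugate of $\kappa_3^{\bar g}(a,b,\alpha)$, and $\bar g=A'+\bar A$. Lemma \ref{lem:comm} therefore yields the key estimate
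\begin{equation}\label{k3}
|\kappa_3^g(\chi_{z',r'},\chi_{z'',r''},\chi_{z,r})|\le Cr^{-1/2},\qquad r,r',r''\ge1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
Write $f_L=b+g_L$, where $b=f_{r_0}$ and $g_L=\int_{r_0}^La_r\,dr/r$. Then $g_L=A+\bar A'$ with
\[
A=-2\sum_ik_i\int_{r_0}^L\alpha_{w_i,r}\frac{dr}r,\qquad A'=-2\sum_i\bar k_i\int_{r_0}^L\alpha_{w_i,r}\frac{dr}r .
\]
By Lemma \ref{lem:split}, $sA$ and $sA'$ are $Cr_0^{-1/2}$-slow for $0\le s\le1$, with $C$ and $C_0$ independent of $r_0$ and $L$. Fix $r_0$ so large that Lemma \ref{lem:proj} applies, and let $P_L$ be the projection for $s=1$. Then
\[
\cD(f_L)=\cD(g_L)\cdot\det\big(1+(e^b-1)P_L\big)\cdot\exp\big(-\kappa_1^0(b)-\tfrac12\kappa_2^0(b,b)-\kappa_2^0(b,g_L)\big).
\]
We examine the three factors.

For the first, $\cD(g_{r_0})=1$. Taylor's formula and \eqref{k3} give
\[
L\partial_L\log\cD(g_L)=\int_0^1(1-s)\,\kappa_3^{sg_L}(g_L,g_L,a_L)\,ds=O(L^{-1/2}\log^2L).
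\]
For the second, \eqref{int} and H\"older's inequality show that $e^b-1$ is bounded in $L^1$. The kernel of $P_L$ is bounded. By \eqref{var} and Lemma \ref{lem:comm}, the kernel of $L\partial_LP_L$ is $O(L^{-1/2})$. Apply Hadamard's inequality to the Fredholm series. The determinant is then $O(1)$, and its derivative $L\partial_L$ is $O(L^{-1/2})$.

For the third, $b$ is bounded in $L^1\cap L^2$, so $\kappa_1^0(b)$ and $\kappa_2^0(b,b)$ are bounded. Moreover $L\partial_L\kappa_2^0(b,g_L)=\kappa_2^0(b,a_L)=\tr(b\dot P)$, where $\dot P$ is \eqref{var} at $P=\Pi$ in the direction $a_L$. This is $O(L^{-1/2})$ for the same reason.

Integrating in $L$ proves the two upper bounds. For real $\vec k$, the determinant is the expectation of $e^{X(b)}$ under the law tilted by $e^{X(g_L)}$. By Jensen's inequality it is at least $\exp\tr(bP_L)\ge1/C$.
\end{proof}

\begin{remark}\label{rem:sphere}
We also need Proposition \ref{prop:loc} for the spherical ensemble, whose weight is $(1+|\lambda|^2)^{-N-1}$. Let $\varrho(\lambda,\mu)=|\lambda-\mu|(1+|\lambda|^2)^{-1/2}(1+|\mu|^2)^{-1/2}$. Replace Euclidean distance by $\sqrt N\varrho$, and $dA$ by spherical area of total mass $N$. Now $\cH$ and $\cV$ consist of the holomorphic and the $W^{1,2}$ sections of the line bundle of degree $N-1$. The set $\Sigma$ is the whole sphere, so $d=0$ and $\theta=1$. Lemma \ref{lem:split} is trivial, with $u=\frac12\chi_{z,r}$ and $\eta=0$. The bound \eqref{Hor} is H\"ormander's estimate for this bundle, and \eqref{pt} is local. Nothing else about the model was used.
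\end{remark}

\section{Arbitrary configurations: proof}\label{se:main}

\begin{proof}[Proof of Theorem \ref{th:main}]
It suffices to argue along subsequences, so we may assume that $\vec k$ converges and that $\rho(z_I)\to\rho_I$. Let $\cD^\#$ be the functional \eqref{D} for the determinantal process with kernel $\cK^\#$. Let $f_L^I$ be the function $f_L$ built from the points $\xi_i$ and the limiting strengths $k_i$, $i\in I$.

Fix $L$. The Fredholm series, the mean and the variance in $\cD(f_L)$ involve the bounded kernel $\Pi(x,y)$ only on the discs $|w-w_i|\le L$. Near a cluster, by Lemma \ref{lem:local}, the rescaled kernel tends to $\cK^\#$ up to conjugation by a unimodular function. It tends to zero between different clusters. By \eqref{Pbd} it also tends to zero if one variable is in an outer disc. By \eqref{int}, $e^{f_L}-1$ is bounded in $L^p$ for some $p>1$, so near each cluster it converges in $L^1$. Similarly $f_L$ converges in $L^2$. Hence
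\begin{equation}\label{fixedL}
\cD(f_L)\to\prod_I\cD^\#\big(f^I_{L\sqrt{\rho_I}}\big),\qquad N\to\infty .
\end{equation}
Apply this first to the Ginibre ensemble with a single cluster, based at $0$ or at $1$. Proposition \ref{prop:loc} shows that $\cG^\#(\vec k,\vec\xi)=\lim_{L\to\infty}\cD^\#(f^I_L)$ exists, and that
\begin{equation}\label{Gcal}
|\cG^\#(\vec k,\vec\xi)-\cD^\#(f^I_L)|\le CL^{-1/3}
\end{equation}
uniformly in $\vec\xi$ subject to \eqref{int}. The limit is holomorphic in $\vec k$ and positive for real $\vec k$. For general $V$, Proposition \ref{prop:loc} and \eqref{fixedL} now give
\begin{equation}\label{modG}
\cD(f_\infty)\to\prod_I\cG^\#(\vec k_I,\vec\xi_I).
\end{equation}

Call a real polynomial in $\vec k$ of degree at most two, without constant term, a \emph{quadratic}. The coefficients of a quadratic are linear functions of its values at the test vectors. Define
\begin{equation}\label{defF}
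F^\#(\vec k,\vec\xi)=e^{q^\#(\vec k)}\,\cG^\#(\vec k,\vec\xi),
\end{equation}
where $q^\#$ is the unique quadratic, depending on $\vec\xi$, for which \eqref{test} holds. This definition does not involve $V$.

The mean and the variance of $X(f_\infty)$ are quadratics, and so is $\log E_N$. Therefore $R_N/E_N=e^{q_N(\vec k)}\cD(f_\infty)$ for a quadratic $q_N$. By Lemma \ref{lem:test} and \eqref{modG}, $q_N(\vec k)\to\sum_Iq^\#(\vec k_I)$ at every test vector. So the coefficients converge, and \eqref{main} follows from \eqref{modG}.
\end{proof}

\section{Boundary asymptotics: proofs}\label{se:edge}

Since $F^\#$ does not depend on $V$, we may compute it in the Ginibre ensemble. Let $D_N(\varphi)=\det(\varphi_{i-j})_{i,j=0}^{N-1}$, where $\varphi_n$ are the Fourier coefficients of $\varphi$. We use the Borodin--Okounkov formula \cite{BO}. Suppose that $\varphi=\varphi_+\varphi_-$, where $\log\varphi_+$ is holomorphic near $|\zeta|\le1$ and $\log\varphi_-$ is holomorphic near $|\zeta|\ge1$, vanishing at $0$ and $\infty$ respectively. Put $b_n=(\varphi_-/\varphi_+)_n$ and $c_n=(\varphi_+/\varphi_-)_{-n}$. Then
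\begin{equation}\label{BO}
D_N(\varphi)=e^{\sum_{n\ge1}n(\log\varphi)_n(\log\varphi)_{-n}}\det\big(1-(b_{N+1+i+j})_{i,j\ge0}\,(c_{N+1+i+j})_{i,j\ge0}\big).
\end{equation}

\subsection{The Toeplitz determinant and Painlev\'e IV}
Put $\mathcal T_N(\nu)=e^{-k\nu}D_N((1-1/\zeta)^ke^{-\nu\zeta})$. For the Ginibre ensemble, \cite[Theorem 3.3]{DS}, which rests on \cite{WW}, states that
\begin{equation}\label{gin}
R_N(k,z)=N^{-kN}\frac{G(N+1+k)}{G(N+1)G(1+k)}\,e^{kN|z|^2}\,\mathcal T_N(N|z|^2).
\end{equation}
It also states that $\sigma_N(\nu)=\nu\,\mathcal T_N'/\mathcal T_N$ solves \eqref{P5} with $(k_1,k_2)=(N+k,k)$. Both statements are given for real $k>-1$ and extend to $\re k>-1$ by analyticity.

\begin{lemma}\label{lem:P4}
$\mathcal T_N(N-x\sqrt N)\to F_k(x)$ locally uniformly for $x\in\C$ and $\re k>-1$.
\end{lemma}
\begin{proof}
Let $\epsilon=N^{-1/2}$ and $\nu=N-x\sqrt N$. Replacing $\zeta$ by $e^{2\epsilon}\zeta$ in the symbol does not change $D_N$, and makes \eqref{BO} applicable. The exponential factor in \eqref{BO} is $e^{k\nu}$. Put $\zeta=e^{\epsilon t}$ and $n=N+y\sqrt N$ in the contour integrals for $b_n$ and $c_n$. Up to reciprocal constants, which cancel in \eqref{BO}, the numbers $b_n/\epsilon$ and $c_n/\epsilon$ are
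\[
\int\Big(\frac{1-e^{-\epsilon t}}{\epsilon}\Big)^{\pm k}\exp\Big(\pm\big[N(e^{\epsilon t}-1-\epsilon t)-x\sqrt N(e^{\epsilon t}-1)-(t-2)y\big]\Big)\frac{dt}{2\pi i},
\]
with the upper and lower signs respectively. We integrate over the part $|\im t|\le\pi/\epsilon$ of the contours that define $a_k$ and $b_k$. In the $\zeta$-plane these are closed curves around $[0,1]$.

On them $\pm\re N(e^{\epsilon t}-1-\epsilon t)\le C-c|t|^2$. This is clear for the vertical line. For the rays it follows from the positivity of $\re(e^\tau-1-\tau)=e^{-a}\cos(a/\sqrt3)-1+a$, where $\tau=-a\pm ia/\sqrt3$. The derivative of this function of $a$ is at least $1-e^{-a}(1+a/3)$.

So the integrands are bounded by $Ce^{-c|t|^2-y}$, and the integrals converge to $e^{-2x}a_k(x+y)$ and $e^{2x}b_k(x+y)$. View the two Hankel matrices as piecewise constant kernels with mesh $\epsilon$. By dominated convergence they converge in Hilbert--Schmidt norm, and so the determinants converge.
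\end{proof}

\begin{proof}[Proof of Theorem \ref{th:one}]
By the asymptotics of the Barnes function, the factor in front of $\mathcal T_N$ in \eqref{gin} is asymptotic to $T_N(k,z)$. Compare \eqref{gin} with \eqref{main} at $z=0$ and at $z=1-\xi/\sqrt N$. Lemma \ref{lem:P4} gives
\begin{equation}\label{single}
F^{\bulk}(k,\xi)=\frac1{G(1+k)},\qquad F^{\edge}(k,\xi)=\frac{F_k(2\re\xi)}{G(1+k)}.
\end{equation}
(In the bulk we may take the charge itself as base point.) Every sequence allowed in \eqref{one} has a subsequence of bulk or edge type, and $F_k(+\infty)=1$. So \eqref{one} follows from Theorem \ref{th:main}, as does the positivity of $F_k$.

The function $v(x)=-N^{-1/2}\sigma_N(N-x\sqrt N)$ converges with its derivatives to $F_k'/F_k$, away from the zeros of $F_k$. Equation \eqref{P5} for $\sigma_N$ reads
\[
N(1-x/\sqrt N)^2(v'')^2=\big(\sqrt N(xv'-v)+2(v')^2+2kv'\big)^2-4(v')^2(v'+N+k)(v'+k).
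\]
Dividing by $N$ and letting $N\to\infty$ gives \eqref{P4}. This limit was taken formally in \cite{DS}.

Now let $k>-1$ be real and let $x=2\xi\to-\infty$. For fixed $L$ we have $\cD^{\edge}(f^I_L)\to1$, because the kernel tends to $0$ on the support of $f^I_L$. Hence $\cG^{\edge}\to1$ by \eqref{Gcal}. By \eqref{test},
\[
F_1=\Phi\sim\frac{e^{-x^2/2}}{\sqrt{2\pi}|x|},\qquad F_2=\Phi^2\big(1+(\log\Phi)''\big)\sim\frac{e^{-x^2}}{2\pi x^4}.
\]
Thus $q^{\edge}(k)=-\frac k2(x^2+\log2\pi)-k^2\log|x|+o(1)$, which is the first part of \eqref{tail}.

For the second part we may assume $k\ne0$, so that $\sigma\not\equiv0$. Put $\omega=\sigma+kx$. Equation \eqref{P4} reads $(\omega'')^2=(x\sigma'-\sigma)^2-4(\sigma')^2\omega'$. At a point where $\omega'<0$ and $\omega''=0$, the function $\sigma$ would therefore vanish to some order $n\ge3$. This is impossible, since the two sides would vanish to orders $2n-4$ and at least $2n-2$. By Rolle's theorem, $\{\omega'<0\}$ has no bounded component. So $\omega$ is monotone near $-\infty$. The first part of \eqref{tail} gives $\int_{\mu x}^x\omega\to k^2\log\mu$ for every $\mu>0$. Monotonicity then gives $x\omega(x)\to-k^2$.
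\end{proof}

\subsection{The lemniscate ensemble}
\begin{proof}[Proof of Corollary \ref{cor:lem}]
By \cite[Lemma 1.1]{DS}, $\mathcal Z_{Nd}(t)$ is a $t$-independent multiple of $e^{(Ntd)^2}\prod_{l=1}^dR_N(l/d-1,t\sqrt d)$, where $R_N$ refers to the Ginibre ensemble. Apply \eqref{one} at $z=t\sqrt d$ and at $z=0$. It remains to use $\sum_l(l/d-1)=-(d-1)/2$ and the positivity of $F_k$.
\end{proof}

\section{Bulk asymptotics: proofs}\label{se:bulk}

For two charges we compute $F^{\bulk}$ on the sphere, where the problem is exactly solvable. With $\varrho$ as in Remark \ref{rem:sphere}, let $R_N^{\rm sph}$ be the expectation of $\prod_j\varrho(\lambda_j,z_1)^{2k_1}\varrho(\lambda_j,z_2)^{2k_2}$ in the spherical ensemble. The Toeplitz determinant below is the one that arises for truncated unitary matrices in \cite{DS,DMMS}.

\begin{lemma}\label{lem:sph}
Let $q^2=1-\varrho(z_1,z_2)^2$ with $0\le q<1$, and let $\re k_1,\re k_2>-1$. Then
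\[
R_N^{\rm sph}=\Big(\frac{\Gamma(N+1)}{\Gamma(N+1+K)}\Big)^N\prod_{l=1}^2\frac{G(N+1+k_l)}{G(N+1)G(1+k_l)}\;D_N\big((1-q/\zeta)^{k_1}(1-q\zeta)^{k_2}\big).
\]
\end{lemma}
\begin{proof}
By analyticity we may take $k_1$ and $k_2$ real and large. Let $Z$ be a standard Gaussian vector in $\C^2$. Then $\lambda=Z_1/Z_2$ is uniform on the sphere and independent of $|Z|$. There are linear forms $\alpha,\beta$ in $Z$ with $|\alpha|=|Z|\varrho(\lambda,z_1)$, $|\beta|=|Z|\varrho(\lambda,z_2)$ and $\E\alpha\bar\beta=q$. Let $\alpha_*,\beta_*$ be the dual basis for the covariance pairing.

Apply Andr\'eief's identity to two bases of the homogeneous polynomials of degree $N-1$. Since $\E|Z|^{2(N-1+K)}=\Gamma(N+1+K)$, we find that $R_N^{\rm sph}$ is a $\vec k$-independent multiple of $\Gamma(N+1+K)^{-N}\det(m_{ij})_{i,j=0}^{N-1}$, where
\[
m_{ij}=\E\big(\alpha^i\beta^{N-1-i}\,\bar\alpha_*^j\bar\beta_*^{N-1-j}\,|\alpha|^{2k_1}|\beta|^{2k_2}\big).
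\]
Gaussian integration by parts turns $\bar\alpha_*$ and $\bar\beta_*$ into $\partial_\alpha$ and $\partial_\beta$. With $n=i-j$ this gives
\[
m_{ij}=\frac{\Gamma(i+1+k_1)\Gamma(N-i+k_2)}{\Gamma(k_1+n+1)\Gamma(k_2-n+1)}\,\E f(\alpha)g(\beta),\qquad f=\alpha^n|\alpha|^{2k_1},\quad g=\beta^{-n}|\beta|^{2k_2}.
\]
Mehler's formula states that
\[
\E f(\alpha)g(\beta)=\sum_{a,b\ge0}\frac{q^{a+b}}{a!\,b!}\,\E(\partial^a\db^bf)\,\E(\db^a\partial^bg),
\]
with distributional derivatives. Only the terms with $a-b=n$ contribute. For these, the two expectations are $\Gamma(k_1+n+1)\,b!\binom{k_1}b$ and $\Gamma(k_2-n+1)\,a!\binom{k_2}a$. This is a direct computation for large strengths, and follows in general by analytic continuation.

Thus $m_{ij}$ is $\Gamma(i+1+k_1)\Gamma(N-i+k_2)$ times the $n$-th Fourier coefficient of $(1+q/\zeta)^{k_1}(1+q\zeta)^{k_2}$. Replace $\zeta$ by $-\zeta$, and fix the constant by setting $\vec k=0$.
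\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
Take $z_l=\xi_l/\sqrt N$ on the sphere, with $s=|\xi_1-\xi_2|^2>0$. Then $q=e^{-\epsilon/2}$ with $N\epsilon\to s$. Apply \eqref{BO} to the symbol of Lemma \ref{lem:sph}. The exponential factor is $(1-q^2)^{-k_1k_2}$. With $\zeta=e^{\epsilon t}$,
\[
b_n=\epsilon\int\frac{(1-e^{-\epsilon(1/2+t)})^{k_1}}{(1-e^{-\epsilon(1/2-t)})^{k_2}}\,e^{-n\epsilon t}\frac{dt}{2\pi i},
\]
taken over the part $|\im t|\le\pi/\epsilon$ of the contour that defines $a_{k_1,k_2}$. The formula for $c_n$ is the same with $k_1$ and $k_2$ exchanged.

On this contour $|1-e^{-\epsilon(1/2\pm t)}|$ is comparable to $\epsilon(1+|t|)$. So $\epsilon^{k_2-k_1-1}b_n\to a_{k_1,k_2}(y)$ when $n\epsilon\to y$, with the bound $Ce^{-n\epsilon/4}$ for $n\ge N$. As in Lemma \ref{lem:P4}, we conclude that
\begin{equation}\label{lim5}
(1-q^2)^{k_1k_2}D_N\big((1-q/\zeta)^{k_1}(1-q\zeta)^{k_2}\big)\to F_{k_1,k_2}(s).
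\end{equation}
Stirling's formula and its analogue for $G$ now give
\[
R_N^{\rm sph}=e^{q_N(\vec k)}\,\frac{s^{-k_1k_2}F_{k_1,k_2}(s)+o(1)}{G(1+k_1)G(1+k_2)}
\]
for some quadratic $q_N$.

On the other hand, the kernel $(1+\lambda\bar\mu)^{N-1}$ of the spherical ensemble rescales to $B^{\bulk}$. So \eqref{fixedL} holds on the sphere, and by Remark \ref{rem:sphere} so does \eqref{modG}. Hence $R_N^{\rm sph}=e^{\tilde q_N(\vec k)}(F^{\bulk}(\vec k,\vec\xi)+o(1))$ for another quadratic $\tilde q_N$.

By residues, $a_{k,0}=0$ and $a_{1,1}(y)=e^{-y/2}$. Thus $F_{k,0}=F_{0,k}=1$ and $F_{1,1}(s)=1-e^{-s}$. By \eqref{test}, the two limiting functions agree and are positive at all five test vectors. It follows that $q_N-\tilde q_N\to0$, and
\[
F^{\bulk}(\vec k,\vec\xi)=\frac{s^{-k_1k_2}F_{k_1,k_2}(s)}{G(1+k_1)G(1+k_2)}.
\]
Now apply Theorem \ref{th:main} along subsequences on which $s$ converges or tends to infinity. In the second case use \eqref{single} and $F_{k_1,k_2}(\infty)=1$. This proves the asymptotic formula.

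It remains to prove \eqref{P5}. Suppose that $k_2=\bar k_1$ and $\re k_1>-\frac12$. Claeys, Its and Krasovsky \cite[Theorem 1.1]{CIK} prove that the left side of \eqref{lim5} tends to a constant multiple of $\exp\int^s\sigma(t)\,dt/t$, where $\sigma$ solves \eqref{P5}. So $sF'_{k_1,k_2}/F_{k_1,k_2}$ solves \eqref{P5} for these parameters. After clearing denominators, the equation is an identity between entire functions of $(k_1,k_2)$. It holds on an open subset of $\{k_2=\bar k_1\}$, and therefore on all of $\C^2$.
\end{proof}

\end{document}
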